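\documentclass[11pt]{article}
\usepackage{amsfonts, amsthm, amssymb, amsmath}
\usepackage{hyperref}

\def\from{\colon}
\def\isom{\cong}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\OO{\mathcal{O}}
\def\HH{\mathbf{H}}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\ord}{ord}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\laurentseries}[1]{(\!(#1)\!)}

\numberwithin{equation}{subsection}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{subsection}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[Theorem]{Definition}

\title{Recovering a local field from a geometric fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

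\begin{document}
\maketitle

\section{Introduction}

Let $E$ be a nonarchimedean local field whose residue field $\FF_q$ has characteristic $p$, and let $C$ be a complete algebraically closed nonarchimedean field containing $\FF_q$. Write $\tilde{D}^*$ for the perfection of the punctured open unit disc over $C$. Lubin--Tate theory gives an action of $E^\times$ on $\tilde{D}^*$, and Weinstein \cite{Weinstein} showed that the quotient
\[ Z=\tilde{D}^*/E^\times \]
has \'etale fundamental group $G_E=\Gal(\overline{E}/E)$. Thus the arithmetic of $E$ is modelled by a kind of compact curve over an algebraically closed field. In this article we ask how much of $E$ can be read from the covering spaces of that curve.

The finite covers are not enough. The Neukirch--Uchida theorem has no local analogue: there are nonisomorphic $p$-adic fields with isomorphic absolute Galois groups \cite{Yamagata}, \cite{JardenRitter}. Joshi \cite{Joshi} has pointed out that, as a result, the absolute Grothendieck conjecture fails for Fargues--Fontaine curves. The finite covers also take no notice of $C$.

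We show that both fields reappear once infinite covers are allowed. Following de Jong \cite{deJong}, call an \'etale map to $Z$ a {\em covering space} if, locally on the Berkovich space of $Z$, it is a disjoint union of finite \'etale covers. Covering spaces are classified by a topological group $\Pi_{E,C}$, whose profinite completion is $G_E$.

\begin{Theorem} \label{MainTheorem} Let $(E,C)$ and $(E',C')$ be two pairs as above, and let $\alpha\from\Pi_{E,C}\to\Pi_{E',C'}$ be an isomorphism of topological groups.
\begin{enumerate}
\item The isomorphism $G_E\to G_{E'}$ induced by $\alpha$ comes from an isomorphism of separable closures $\overline{E}\to\overline{E}{}'$ which carries $E$ onto $E'$.
\item The topological fields $C$ and $C'$ are isomorphic.
\end{enumerate}
Consequently $\Pi_{E,C}\isom\Pi_{E',C'}$ if and only if $E\isom E'$ and $C\isom C'$.
\end{Theorem}

There is no restriction on $p$ or on the characteristic of $E$. Part (1) is a Neukirch--Uchida theorem for local fields. Since $Z$ and the adic Fargues--Fontaine curve $X$ have the same covering spaces, the theorem also says that $X$ is determined up to isomorphism by its de Jong fundamental group.

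The main step toward (1) is a description of the ramification filtration in terms of the group $\Pi=\Pi_{E,C}$ alone. Let $\Pi^0\subset\Pi$ be the preimage of the inertia subgroup of $G_E$.

\begin{Theorem} \label{RamificationTheorem} Let $L/E$ be a finite Galois extension with group $G$, and let $R$ be a subgroup of the inertia group $G^0$. The following are equivalent.
\begin{enumerate}
\item $R$ is one of the ramification groups $G^u$, $u\geq 0$.
\item The map $\Pi^0\to G^0$ factors through a discrete quotient $\Lambda$ of $\Pi^0$, and there is a compact subgroup of $\Pi^0$ whose image in $\Lambda$ is a maximal finite subgroup and whose image in $G^0$ is $R$.
\end{enumerate}
\end{Theorem}

Here is an outline of the proofs. By the theory of the field of norms, the decomposition group in $G$ of a Berkovich point of $X$ is a ramification group, and all ramification groups occur (\S\ref{Stabilizers}). So we must recognize decomposition groups group-theoretically. As $X$ is one-dimensional, its covers give rise to actions of $\Pi^0$ on trees, and a compact subgroup fixes a vertex. In the other direction, we use an equation of Abhyankar to build a cover whose decomposition group at a given point is not solvable. The stabilizer of a branch at that point is always solvable, so this decomposition group fixes just one vertex of the tree, and is therefore maximal. This proves Thm. \ref{RamificationTheorem}. Part (1) of Thm. \ref{MainTheorem} then follows from the theorem of Mochizuki and Abrashkin that the filtered Galois group determines a local field. For part (2) we apply the same recognition principle to Artin--Schreier covers of the punctured disc. Those of conductor at most one give the additive group of $\OO_C$, and the critical points of those of the next conductor give its multiplication.

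Several of these ideas have precedents. The use of compact subgroups and trees to find points of a curve is due to Mochizuki \cite{MochizukiSemigraphs} and Lepage \cite{LepageRNS}, in the setting of tempered fundamental groups of algebraic curves. Lepage \cite{LepageMetric} extracts metric information from the loci where wild cyclic covers split. Tamagawa \cite{Tamagawa} uses Artin--Schreier covers to detect additive structure on the affine line. The description of ramification groups by connected components of discs goes back to Deligne \cite{Deligne} and Abbes--Saito \cite{AbbesSaito}.

Thm. \ref{MainTheorem} stops short of the strongest form of the Grothendieck conjecture. We do not prove that $\alpha$ itself is induced by an isomorphism of curves, and we prove nothing about homomorphisms other than isomorphisms.

\section{Covering spaces of the Fargues--Fontaine curve}

\subsection{The spaces $Y$, $X$ and $Z$}

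We use the language of diamonds \cite{ScholzeDiamonds}, \cite{ScholzeWeinstein}. Recall that an analytic adic space and its diamond have the same \'etale site, and that finite \'etale covers satisfy pro-\'etale descent.

Fix a uniformizer $\pi\in E$. Let $E_n\subset\overline{E}$ be the field of $\pi^n$-torsion points of the Lubin--Tate module, and let $E_\infty=\bigcup E_n$. Put $U=\OO_E^\times=\Gal(E_\infty/E)$ and $U_n=1+\pi^n\OO_E$. The tilt of $\hat{E}_\infty$ is $\FF_q\laurentseries{t^{1/p^\infty}}$, on which $U$ acts through the reductions of the Lubin--Tate series. In particular
\begin{equation} \label{Congruence}
\gamma(t)\equiv t \pmod{t^{q^n}},\qquad \gamma\in U_n.
\end{equation}

For a field $E\subset M\subset\overline{E}$, put
\[ Y_M=\Spd C\times_{\Spd\FF_q}\Spd\hat{M}, \]
and abbreviate $Y=Y_E$ and $Y_n=Y_{E_n}$. If $M/E$ is Galois, then $Y_M\to Y$ is a $\Gal(M/E)$-torsor. The space $Y_{E_\infty}$ is the perfection $\tilde{D}^*$ of the rigid space $D^*=\set{0<\abs{t}<1}$ over $C$. We identify the \'etale sites of $D^*$ and $\tilde{D}^*$.

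The adic Fargues--Fontaine curve is $X=Y/\phi^\Z$, where $\phi$ comes from the $q$th power map of $C$. On the other hand $Z=Y/\pi^\Z$, and $\pi$ acts on $Y$ as $\phi^{-1}$ up to absolute Frobenius \cite[\S4]{Weinstein}. Hence $X$ and $Z$ have the same \'etale site and the same topological space, and from now on we work with $X$.

\begin{Theorem}[{\cite[\S\S3--4]{Weinstein}}] \label{FiniteCovers} Extension of scalars is an equivalence between finite \'etale $E$-schemes and finite \'etale covers of $X$.
\end{Theorem}

Under this equivalence the unramified extension of degree $n$ corresponds to $Y/\phi^{n\Z}$.

We write $\abs{S}$ for the Berkovich space of $S$, and $\mathcal{H}(x)$ for the completed residue field at $x\in\abs{S}$. An open subset of $\abs{S}$ determines an open subspace of $S$, denoted by the same letter. These are the only open subspaces we consider. We have $\abs{Y}=\abs{D^*}/U$, and $\abs{X}=\abs{D^*}/E^\times$ is compact Hausdorff. More generally, the Berkovich space of a finite \'etale cover of an open subset of $X$ or $Y$ is the quotient of a smooth Berkovich curve over $C$ by a group action. It is therefore locally path connected. For the topology of Berkovich curves we refer to \cite[Ch. 4]{BerkovichSpectral} and \cite{BPR}. A point of $\abs{Y}$ is {\em of type 2} if it is the image of a type 2 point of $\abs{D^*}$.

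The following remark will be used repeatedly. Let a group $\Lambda$ act on a locally connected space $T$, let $N\subset\Lambda$ be normal, and let $V\subset T/\Lambda$ be open and connected. Let $\Omega$ be a component of the preimage of $V$ in $T$. Then the image of $\Omega$ in $T/N$ is a component of the preimage of $V$ there, and its stabilizer in $\Lambda/N$ is the image of the stabilizer of $\Omega$. Indeed, the images of the various $\Omega$ are open, and any two are equal or disjoint. In particular, $\Lambda$ permutes the $\Omega$ transitively.

\begin{lemma} \label{TwoOpens} Given an open cover of $\abs{X}$, one can write $\abs{X}=V_0\cup V_1$ with $V_0$ and $V_1$ open, in such a way that every component of $V_0$ or $V_1$ lies in a member of the cover.
\end{lemma}

\begin{proof} The relatively compact open subsets with finite boundary form a basis for $\abs{D^*}$. The image in $\abs{X}$ of such a set $O$ is open, and its boundary lies in the image of $\partial O$. So we may assume that the given cover consists of finitely many sets $O_i$, each with finite boundary. Let $T$ be the union of these boundaries, and let $V_0=\abs{X}\backslash T$. A component of $V_0$ which meets $O_i$ is contained in $O_i$. For $V_1$, take a union of small disjoint neighborhoods of the points of $T$.
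\end{proof}

\subsection{The de Jong fundamental group}

\begin{defn} A {\em covering space} of $X$ is an \'etale map $S\to X$ such that every point of $\abs{X}$ has an open neighborhood over which $S$ is a disjoint union of finite \'etale covers. For a geometric point $\overline{x}$, let $F_{\overline{x}}$ be the fiber functor on covering spaces. Fix a base point $\overline{x}$ coming from $Y_{\overline{E}}$, and put
\[ \Pi=\Pi_{E,C}=\Aut F_{\overline{x}}, \]
with the topology of pointwise convergence.
\end{defn}

The next proposition is proved in \cite[\S2]{deJong} for Berkovich analytic spaces. As $X$ is not of finite type over a field, we recall the argument.

\begin{prop} \label{GaloisTheory} The functors $F_{\overline{y}}$ are all isomorphic. The functor $F_{\overline{x}}$ is an equivalence between connected covering spaces of $X$ and transitive discrete $\Pi$-sets.
\end{prop}

\begin{proof} Let $\ell\from[0,1]\to\abs{X}$ be a path, and choose a geometric point $\overline{x}_\tau$ above each $\ell(\tau)$. A {\em chain} $c$ consists of a subdivision $0=\tau_0<\dots<\tau_n=1$ and connected open sets $V_i\supset\ell([\tau_{i-1},\tau_i])$. Let $\mathcal{C}_c$ be the category of covering spaces which are disjoint unions of finite \'etale covers over each $V_i$. The \'etale paths in $V_i$ from $\overline{x}_{\tau_{i-1}}$ to $\overline{x}_{\tau_i}$ form a nonempty profinite set. Composing them, we get a nonempty compact set $K_c$ of isomorphisms $F_{\overline{x}_0}\to F_{\overline{x}_1}$ on $\mathcal{C}_c$. The chains are directed under refinement, and every covering space lies in some $\mathcal{C}_c$. An element of the nonempty set $\varprojlim K_c$ gives the first claim.

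Let $S$ be a connected covering space, and let $s,s'\in F_{\overline{x}}(S)$. The same argument applies to $S$, and gives an isomorphism $F_s\isom F_{s'}$ on covering spaces of $S$. Its restriction to those pulled back from $X$ is an element of $\Pi$. This element carries $s$ to $s'$, by naturality for the diagonal $S\to S\times_X S$. So $\Pi$-orbits correspond to connected components, and full faithfulness follows by considering graphs.

Finally, a transitive discrete $\Pi$-set is the quotient of some $F_{\overline{x}}(S)$ by an equivalence relation, which corresponds to a union $R$ of components of $S\times_X S$. Over a small connected open set $V$, both $S$ and $R$ are given by discrete sets with an action of the profinite fundamental group of $V$. Thus $S/R$ exists locally, and hence globally, as a covering space.
\end{proof}

By Thm. \ref{FiniteCovers}, the profinite completion of $\Pi$ is $G_E$. The preimage $\Pi^0$ of the inertia subgroup is the open subgroup which corresponds to the covering space $Y\to X$.

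By a {\em Galois cover} of $Y$ we will mean a connected torsor $S\to Y$ under a discrete group $\Lambda$, such that $S\to X$ is a covering space. Galois covers correspond to discrete quotients $\Pi^0\to\Lambda$. Since $Y\to X$ splits locally, every connected finite \'etale Galois cover of $Y$ is an example.

For $x\in\abs{Y}$, Prop. \ref{GaloisTheory} gives a continuous homomorphism from the absolute Galois group of $\mathcal{H}(x)$ to $\Pi^0$, well defined up to conjugation. Its image $D_x$ is compact. For a Galois cover $S$ with group $\Lambda$, the conjugates of the image of $D_x$ in $\Lambda$ are the stabilizers of the points of $\abs{S}$ above $x$.

\subsection{Ramification groups as stabilizers}
\label{Stabilizers}

\begin{prop} \label{RamificationStabilizers} Let $L/E$ be a finite Galois extension with group $G$.
\begin{enumerate}
\item If $V\subset\abs{Y}$ is open and connected, then the stabilizer in $G$ of a component of its preimage in $Y_L$ equals $G^u$ for some $u\geq 0$.
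\item For each $u\geq 0$, the group $G^u$ is the stabilizer of a point of $\abs{Y_L}$ lying above a point of type 2.
\end{enumerate}
\end{prop}

\begin{proof} Let $M=LE_\infty$ and $\mathcal{G}=\Gal(M/E)$. The extension $M/E$ is strictly arithmetically profinite. We use the following facts about its field of norms $k\laurentseries{s}$ \cite[\S\S3.3, 4.3]{Wintenberger}. First, the tilt of $\hat{M}$ is the completed perfection of $k\laurentseries{s}$. Second, the inertia group $\mathcal{G}^0$ acts $k$-linearly, and for real $j\geq 0$ we have
\[ \set{\gamma\in\mathcal{G}^0 : \ord_s(\gamma(s)-s)\geq j+1}=\mathcal{G}^{\varphi(j)}. \]
Here the Herbrand function $\varphi$ is an increasing homeomorphism of $[0,\infty)$.

Thus $Y_M$ is a disjoint union of perfected punctured discs with coordinate $s$, permuted simply transitively by $\mathcal{G}/\mathcal{G}^0$. An element $\gamma\in\mathcal{G}^0$ acts on each disc isometrically, and it moves a classical point $a$ by the distance $\abs{a}^{\ord_s(\gamma(s)-s)}$. A point of type 2 is the Gauss point of a closed disc with center $a\neq 0$ and radius $\abs{a}^{j+1}$, for some $j\geq 0$. Its stabilizer is therefore $\mathcal{G}^{\varphi(j)}$. All rational $j\geq 0$ occur. Since $u\mapsto G^u$ is a left continuous step function, this proves (2).

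For (1), let $\Omega$ be a component of the preimage of $V$ in $Y_M$. Suppose $\gamma\Omega=\Omega$; then $\gamma\in\mathcal{G}^0$. Choose $y\in\Omega$ of type 2. The Berkovich disc is uniquely arcwise connected, so $\Omega$ contains the arc from $y$ to $\gamma y$. This arc passes through the Gauss point of the smallest closed disc containing $y$ and $\gamma y$, and $\gamma$ fixes that point. Hence the stabilizer of $\Omega$ is a union of groups $\mathcal{G}^u$. Its image in the finite group $G$ is one of the $G^u$.
\end{proof}

\section{Finite subgroups of discrete quotients}

\subsection{Trees}

Call an open cover $\abs{Y}=V_0\cup V_1$ {\em uniform} if every point of $\abs{X}$ has an open neighborhood such that each component of its preimage in $\abs{Y}$ lies in $V_0$ or in $V_1$.

Given such a cover and a Galois cover $S\to Y$, define a bipartite graph $\mathcal{N}(S)$ as follows. Its vertices are the components of the preimage of $V_0$ in $S$, together with the components of the preimage of $V_1$. Its edges are the components of the preimage of $V_0\cap V_1$. This graph is connected, and the Galois group acts on it without inversions.

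\begin{lemma} \label{Tree} Every Galois cover $S\to Y$ is dominated by a Galois cover $\tilde{S}\to Y$ such that $\mathcal{N}(\tilde{S})$ is a tree, and such that each vertex of $\mathcal{N}(\tilde{S})$, considered as an open subspace of $\tilde{S}$, maps isomorphically onto a vertex of $\mathcal{N}(S)$.
\end{lemma}

\begin{proof} Let $\mathcal{T}$ be the universal cover of $\mathcal{N}(S)$. For each vertex of $\mathcal{T}$ take a copy of the corresponding open subspace of $S$, and glue these copies according to the edges of $\mathcal{T}$. The result is a connected torsor $\tilde{S}\to S$ under the fundamental group of $\mathcal{N}(S)$, and $\mathcal{N}(\tilde{S})=\mathcal{T}$. Automorphisms of $S/Y$ lift to $\mathcal{T}$ and hence to $\tilde{S}$, so $\tilde{S}\to Y$ is a torsor under a discrete group.

It remains to see that $\tilde{S}$ is a covering space of $X$. Over a small open subset of $X$, the space $S$ is a disjoint union of connected finite \'etale covers. By uniformity we may assume that each of these lies in a vertex of $\mathcal{N}(S)$. Then $\tilde{S}\to S$ splits over each of them.
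\end{proof}

\subsection{Covers with a nonsolvable decomposition group}

Let $Q=p^2$ and
\[ P(s,T)=T^{Q+1}-sT+1. \]
This polynomial defines a finite \'etale cover of the affine $s$-line. Its Galois group over $k(s)$ is $\PSL_2(\FF_Q)$, for every algebraically closed field $k$ of characteristic $p$ \cite[Appendix]{Abhyankar}. This group is not solvable. For a function $g$ on a perfectoid space of characteristic $p$, let $W(g)$ be the finite \'etale cover defined by $P(g,T)$.

\begin{lemma} \label{NearestRoot} Let $g_1,g_2$ be two such functions, and put $\mu=\max(1,\abs{g_1})$. Suppose that $\abs{g_1-g_2}<\mu^{-4}$ at all Berkovich points. Then there is a unique isomorphism $W(g_1)\to W(g_2)$ which moves each root by a distance less than $\mu^{-2}$.
\end{lemma}

\begin{proof} Let $\theta$ be a root of $P(g_1,T)$, so that $\abs{\theta}\leq\mu$ and $\theta^Q-g_1=-1/\theta$. The equation $P(g_2,\theta+h)=0$ is equivalent to
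\[ h=\theta(\theta+h)(g_1-g_2+h^Q). \]
The right side maps the disc $\abs{h}<\mu^{-2}$ to itself and strictly decreases distances. Iteration from $h=0$ converges to the unique solution in this disc, uniformly on compact sets. Exchanging $g_1$ and $g_2$ gives the inverse morphism.
\end{proof}

\begin{prop} \label{Nonsolvable} Let $x\in\abs{Y}$ be of type 2. There is a finite Galois cover of $Y$ in which the points above $x$ have nonsolvable stabilizers.
\end{prop}

\begin{proof} Lift $x$ to a point $\tilde{x}\in\abs{D^*}$. This is the Gauss point of a disc $\abs{t-a}\leq\abs{c}$, where $0<\abs{c}\leq\abs{a}<1$. Fix $r$ with $\abs{a}<r<1$, and put
\[ g=\frac{a}{t}\quad\text{if }\abs{c}=\abs{a},\qquad\quad g=\frac{t-a}{c}\left(\frac{a}{t}\right)^N\quad\text{if }\abs{c}<\abs{a}. \]
For $N$ large we have $\abs{g}<1$ on $\set{\abs{t}\geq r}$. Also, the residue field of $\mathcal{H}(\tilde{x})$ is the rational function field generated by the reduction of $g$ over the residue field of $C$. So the Galois group of $P(g,T)$ over $\mathcal{H}(\tilde{x})$ is $\PSL_2(\FF_Q)$.

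We claim that $W(g)$ descends to $Y_n$ for large $n$. Let $\mu=\max(1,\abs{g})$, and let $d$ be the degree of $g$ as a polynomial in $1/t$. By \eqref{Congruence} there is a constant $A\geq 1$ such that
\[ \mu\leq A\abs{t}^{-d},\qquad \abs{g\circ\gamma-g}\leq A\abs{t}^{q^n-1-d} \]
for all $n\geq 1$ and $\gamma\in U_n$. For large $n$ this gives $\abs{g\circ\gamma-g}<\mu^{-4}$ on $\set{\abs{t}\leq r}$. The same inequality holds on $\set{\abs{t}\geq r}$, because $\abs{g}<1$ there. Now apply Lemma \ref{NearestRoot} to the two pullbacks of $g$ to $\tilde{D}^*\times\underline{U_n}$. The resulting isomorphism satisfies the cocycle condition by uniqueness, and the claim follows.

The descended cover is finite \'etale over $Y$. Any finite Galois cover of $Y$ which splits it has the required property.
\end{proof}

\begin{lemma} \label{Branches} Let $W\to Y$ be a finite Galois cover with group $A$, and let $x\in\abs{Y}$ be of type 2. Then $x$ has a connected open neighborhood $V$ such that:
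\begin{enumerate}
\item each component of the preimage of $V$ in $W$ contains exactly one point above $x$;
\item each component of the preimage of $V\backslash\set{x}$ has solvable stabilizer in $A$.
\end{enumerate}
\end{lemma}

\begin{proof} Let $W_\infty=W\times_Y\tilde{D}^*$. Then $\abs{W_\infty}$ is a smooth Berkovich curve with an action of the compact group $A\times U$, and the quotient is $\abs{Y}$. By \eqref{Congruence}, a type 2 point of $\abs{D^*}$ has open stabilizer in $U$. So the fiber of $\abs{W_\infty}$ over $x$ is finite.

Choose disjoint, uniquely arcwise connected open neighborhoods of the points in this fiber. The map $\abs{W_\infty}\to\abs{Y}$ is closed, so we can choose $V$ with preimage contained in their union. Since $A\times U$ permutes the components of that preimage transitively, each of them contains exactly one point of the fiber. Passing to the quotient by $U$ gives (1).

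The components of the preimage of $V\backslash\set{x}$ in $W_\infty$ now correspond to the branches of $W_\infty$ at the points of the fiber. The stabilizer in $A$ of a branch is the decomposition group of a rank 2 valuation with algebraically closed residue field. It is thus an inertia group, and hence solvable. As $U$ is abelian, the stabilizer of the branch in $A\times U$ is solvable too. The stabilizers in (2) are quotients of these groups.
\end{proof}

\subsection{Distinguished subgroups}

The following definition refers only to the topological group $\Pi^0$.

\begin{defn} Let $A$ be a finite discrete quotient of $\Pi^0$. A subgroup $B\subset A$ is {\em distinguished} if there exist a discrete quotient $\Lambda$ of $\Pi^0$ dominating $A$, and a compact subgroup $H\subset\Pi^0$, such that the image of $H$ in $\Lambda$ is a maximal finite subgroup and the image of $H$ in $A$ is $B$.
\end{defn}

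\begin{Theorem} \label{Recognition} Let $W\to Y$ be a finite Galois cover with group $A$.
\begin{enumerate}
\item If $w\in\abs{W}$ lies above a point of type 2, then its stabilizer $A_w$ is distinguished.
\item Every distinguished subgroup of $A$ is the stabilizer of a component of the preimage in $W$ of a connected open subset of $\abs{Y}$.
\end{enumerate}
\end{Theorem}

\begin{proof} We use two facts about actions on trees without inversions \cite[Ch. I]{SerreTrees}: a finite group fixes a vertex, and a nonempty fixed locus is a subtree.

(1) Let $x$ be the image of $w$. By Prop. \ref{Nonsolvable}, there is a finite Galois cover $S$ dominating $W$ in which the points above $x$ have nonsolvable stabilizers. Choose a neighborhood $V$ of $x$ by applying Lemma \ref{Branches} to $S$. The sets $V_0=\abs{Y}\backslash\set{x}$ and $V_1=V$ form a uniform cover. Let $\tilde{S}$ be the cover provided by Lemma \ref{Tree}, and let $\Lambda$ be its Galois group.

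Pick $s\in\abs{\tilde{S}}$ above $w$, and let $v$ be the vertex of $\mathcal{N}(\tilde{S})$ which contains it. Then $s$ is the only point of $v$ above $x$, so $\Lambda_v=\Lambda_s$. This group is finite and nonsolvable, it is the image of a conjugate of $D_x$, and it maps onto $A_w$. It also embeds in the Galois group of $S$. Hence, by Lemma \ref{Branches}(2), the stabilizer of every edge at $v$ is solvable. So $\Lambda_v$ fixes no edge at $v$, and $v$ is its only fixed vertex. A finite subgroup containing $\Lambda_v$ fixes some vertex, which must be $v$. Therefore $\Lambda_v$ is a maximal finite subgroup.

(2) Let $B$, $\Lambda$ and $H$ be as in the definition. Let $S\to Y$ be the Galois cover with group $\Lambda$, and let $\overline{H}$ be the image of $H$ in $\Lambda$. Cover $\abs{X}$ by open sets over which $S$ is a disjoint union of finite \'etale covers, and apply Lemma \ref{TwoOpens}. Pulling back the result to $Y$ gives a uniform cover $\abs{Y}=V_0\cup V_1$. Each vertex of $\mathcal{N}(S)$ is then finite \'etale over an open subset of $X$. Since $\Lambda$ acts freely on geometric fibers, the vertex stabilizers are finite.

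Let $\tilde{S}$ be as in Lemma \ref{Tree}. The compact group $H$ has finite image in the Galois group of $\tilde{S}$, so it fixes a vertex of the tree $\mathcal{N}(\tilde{S})$. Thus $\overline{H}$ fixes a vertex $v$ of $\mathcal{N}(S)$, and by maximality $\overline{H}=\Lambda_v$. Now $v$ is a component of the preimage of a component of $V_0$ or $V_1$, and $B$ is the stabilizer of its image in $W$.
\end{proof}

\begin{proof}[Proof of Thm. \ref{RamificationTheorem}] A component of $Y_L$ is a Galois cover of $Y$ with group $G^0$. By Thm. \ref{Recognition} and Prop. \ref{RamificationStabilizers}, the distinguished subgroups of $G^0$ are exactly the $G^u$.
\end{proof}

\section{Proof of the main theorem}

Fix an isomorphism $\alpha\from\Pi_{E,C}\to\Pi_{E',C'}$, and let $\overline{\alpha}\from G_E\to G_{E'}$ be its profinite completion. A prime will mark objects attached to $(E',C')$.

\subsection{The field $E$}

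By local class field theory, $G_E^{\mathrm{ab}}$ determines $p$, $q$, and the characteristic of $E$. Applying this to open subgroups shows, as usual, that $\overline{\alpha}$ preserves residue degrees and ramification indices. Hence it preserves inertia and wild inertia. In particular $\alpha(\Pi^0)=\Pi'^{\,0}$.

\begin{prop} \label{Filtered} We have $\overline{\alpha}(G_E^u)=G_{E'}^u$ for all $u\geq 0$.
\end{prop}

\begin{proof} By Thm. \ref{RamificationTheorem}, $\overline{\alpha}$ preserves the set of ramification groups of each finite quotient. We must show that it preserves their numbering.

Let $0<v<u$, and put $H=\overline{\alpha}(G_E^u)$. In every finite quotient of $G_{E'}$, one of the images of $H$ and $G_{E'}^v$ contains the other. So one of $H$ and $G_{E'}^v$ contains the other.

Choose a finite tame Galois extension $K/E$ whose ramification index $e$ satisfies $\lceil ev\rceil<\lceil eu\rceil$. Let $K'/E'$ correspond to it, and let $q_K$ be the common cardinality of their residue fields. We have $G_E^u=G_K^{eu}$. By class field theory, the image of this group in $G_K^{\mathrm{ab}}$ has index $q_K^{\lceil eu\rceil-1}$ in the image of wild inertia. The same is then true of the image of $H$ in $G_{K'}^{\mathrm{ab}}$. For $G_{E'}^v$ the corresponding index is $q_K^{\lceil ev\rceil-1}$, which is smaller. So $H$ does not contain $G_{E'}^v$, and therefore $H\subset G_{E'}^v$.

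Letting $v$ increase to $u$ gives $H\subset G_{E'}^u$. Equality follows by symmetry.
\end{proof}

\begin{Theorem}[Mochizuki \cite{MochizukiLocal}, Abrashkin \cite{Abrashkin1}, \cite{Abrashkin2}] \label{MochizukiAbrashkin} Let $E$ and $E'$ be nonarchimedean local fields of the same characteristic. An isomorphism $G_E\to G_{E'}$ which respects the ramification filtrations in the upper numbering is induced by an isomorphism of separable closures carrying $E$ onto $E'$.
\end{Theorem}

Together with Prop. \ref{Filtered}, this proves Thm. \ref{MainTheorem}(1).

\subsection{Artin--Schreier covers}

We may now assume that $E'=E$ and that $\overline{\alpha}$ is the identity. We use the same Lubin--Tate tower on both sides. Let $\Pi_n\subset\Pi^0$ be the preimage of $U_n$, so that $\alpha(\Pi_n)=\Pi'_n$. Put
\[ \HH=\varinjlim_n H^1(Y_n,\FF_p)=\varinjlim_n\Hom(\Pi_n,\FF_p), \]
where the homomorphisms are continuous. Then $\alpha$ induces an additive bijection $\alpha_*\from\HH\to\HH'$.

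Let $\wp(y)=y^p-y$. Since $H^1(D^*,\OO)=0$, we have
\[ H^1(D^*,\FF_p)=\OO(D^*)/\wp\,\OO(D^*). \]
A class on $Y_n$ which becomes trivial on the connected space $D^*$ comes from a character of $U_n$, and so vanishes in $\HH$. Thus $\HH$ is a subgroup of $H^1(D^*,\FF_p)$. We use the same letter for a function and its class. A class {\em splits} at $x$ if it is trivial over $\mathcal{H}(x)$.

\begin{lemma} \label{Transfer} Let $f_1,\dots,f_k\in\HH$, and let $x\in\abs{D^*}$ be of type 2. For every large $n$ there is a nonempty connected open set $\Omega'\subset\abs{Y'_n}$ such that, for each $i$, the class $\alpha_*f_i$ is trivial on $\Omega'$ if and only if $f_i$ splits at $x$.
\end{lemma}

\begin{proof} Let $x_n\in\abs{Y_n}$ be the image of $x$. The absolute Galois group of $\mathcal{H}(x)$ is the intersection of those of the $\mathcal{H}(x_n)$. So for large $n$, the class $f_i$ splits at $x$ if and only if it splits at $x_n$.

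Let $W\to Y$ be a finite Galois cover which dominates $Y_n$ and trivializes the $f_i$. Let $A$ be its group, and let $A_n=\Gal(W/Y_n)$. Choose $w\in\abs{W}$ above $x_n$. Then $f_i$ is a character of $A_n$, and it splits at $x$ if and only if it vanishes on $A_w\cap A_n$.

Let $W'\to Y'$ correspond to $W$ under $\alpha$. By Thm. \ref{Recognition}(1), $A_w$ is distinguished, and hence so is $\alpha(A_w)$. By Thm. \ref{Recognition}(2), $\alpha(A_w)$ is the stabilizer of a component of the preimage in $W'$ of a connected open set. Let $\Omega'$ be the image of this component in $Y'_n$. The component is a connected Galois cover of $\Omega'$ with group $\alpha(A_w\cap A_n)$, which proves the lemma.
\end{proof}

From now on we use the coordinate $z=1/t$, so that $D^*=\set{\abs{z}>1}$. For $b\in C$ and $\rho\in\abs{C^\times}$, let $\eta(b,\rho)$ be the Gauss point of the disc $\abs{z-b}\leq\rho$. It lies in $D^*$ when $\max(\abs{b},\rho)>1$.

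Let $f\in C[z]$, and write $f(b+w)=\sum a_iw^i$. Modulo $\wp$, this is equivalent to $\sum_{p\nmid i}c_iw^i$, where $c_i=\sum_{k\geq 0}a_{ip^k}^{1/p^k}$. We have the standard criterion
\begin{equation} \label{Criterion}
f\text{ splits at }\eta(b,\rho)\iff \abs{c_i}\rho^i<1\text{ for all $i$ prime to $p$}.
\end{equation}
Indeed, a function of absolute value less than 1 lies in the image of $\wp$. Conversely, a nonzero polynomial over the residue field of $C$ whose exponents are prime to $p$ is neither a $p$th power nor of the form $\wp(h)$ in the rational function field.

For $m\geq 1$ prime to $p$, put
\[ \mathcal{V}_m=\Big\{\sum_{1\leq i\leq m,\ p\nmid i}c_iz^i \;:\; c_i\in\OO_C\Big\}. \]
By \eqref{Criterion} at $\eta(0,\rho)$ for large $\rho$, this group injects into $H^1(D^*,\FF_p)$. The criterion also shows that the type 2 points at which $z^m$ splits are those of the open set
\[ O_m=\bigcup_{\abs{b}>1}\set{\abs{z-b}<\abs{b}^{1-m}}. \]

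\begin{lemma} \label{Triviality} We have $\mathcal{V}_m\subset\HH$. Moreover, let $f\in\mathcal{V}_m$ and $0\neq e\in\OO_C$. For $n$ large, the following hold for every open set $\Omega\subset\abs{Y_n}$, with preimage $\tilde{\Omega}\subset\abs{D^*}$.
\begin{enumerate}
\item If $z^m$ splits at all type 2 points of $\tilde{\Omega}$, then $f$ is trivial on $\Omega$.
\item If $ez$ splits at all type 2 points of $\tilde{\Omega}$, then $ez$ is trivial on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof} Suppose $q^n>m+1$. By \eqref{Congruence}, we have $\abs{f\circ\gamma-f}<1$ on $D^*$ for $\gamma\in U_n$. Let $h_\gamma$ be the unique function with $\wp(h_\gamma)=f\circ\gamma-f$ and $\abs{h_\gamma}<1$. The substitutions $y\mapsto y+h_\gamma$ define a continuous descent datum on the torsor $\wp(y)=f$. So $f\in\HH$.

Let $O\subset\abs{D^*}$ be a $U_n$-stable open set on which $\abs{f-a}<1$ for some constant $a$. Over $O$ the torsor has a section which is the sum of a constant and a function of absolute value less than 1. Such a section is determined by the constant, so it is invariant under the descent datum. Thus $f$ is trivial on $O/U_n$.

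This applies to each of the discs which make up $O_m$, so $f$ is trivial on $O_m/U_n$. The complement of $O_m$ is stable under moving toward $z=\infty$. An open set which meets this complement therefore meets it in a point of type 2. So in (1) we have $\tilde{\Omega}\subset O_m$, and (1) follows. The proof of (2) is the same, with $f=ez$, and with the discs of $O_m$ replaced by the intersections with $D^*$ of all open discs of radius $1/\abs{e}$.
\end{proof}

\begin{lemma} \label{Polynomial} If $f\in H^1(D^*,\FF_p)$ splits at all type 2 points of $O_m$, then $f\in\mathcal{V}_m$.
\end{lemma}

\begin{proof} Write $f=\sum_{i\in\Z}a_iz^i$. Given $R>1$, discard the terms with $\abs{a_i}R^i<1$, and reduce the finitely many others modulo $\wp$. This gives a Laurent polynomial
\[ f_R=\sum_{p\nmid i}c_i(R)z^i, \]
which is equivalent to $f$ on $\set{\abs{z}=R}$.

Suppose that $R\in\abs{C^\times}$, and put $N=\max_i\abs{c_i(R)}R^i$. We claim that $N\leq R^m$. If not, choose $b$ with $\abs{b}=R$ and $\abs{f_R'(b)}=N/R$, and put $\rho=R/N$. On the disc $\abs{z-b}\leq\rho$, the linear Taylor term of $f_R$ has norm 1, and the higher terms have smaller norm. So $f$ does not split at $\eta(b,\rho)$. But this point lies in $O_m$, since $\rho<R^{1-m}$. This proves the claim.

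For $i>0$ prime to $p$, the series $c_i=\sum_ka_{ip^k}^{1/p^k}$ converges, because the positive part of $f$ is entire. We have $\abs{c_i-c_i(R)}R^i<1$ for all $R>1$. By the claim, $\abs{c_i}\leq R^{m-i}$ for a dense set of $R>1$. Hence $c_i\in\OO_C$, and $c_i=0$ for $i>m$.

For $i<0$ and any $R>1$, choose $R_0\in\abs{C^\times}$ with $1<R_0<R^{1/(m+1)}$. The terms of negative degree which are kept for $R$ are also kept for $R_0$, so $\abs{c_i(R)-c_i(R_0)}R^i<1$. The claim gives
\[ \abs{c_i(R_0)}R^i\leq R_0^m(R/R_0)^i\leq R_0^{m+1}/R<1. \]
Thus $\abs{c_i(R)}R^i<1$.

It follows that $f-\sum_{i>0}c_iz^i$ splits at every point of $\abs{D^*}$. The corresponding torsor is then a topological covering \cite[Thm. 3.4.1]{BerkovichEtale}. It is trivial, because $\abs{D^*}$ is simply connected.
\end{proof}

\begin{prop} \label{VmPreserved} We have $\alpha_*\mathcal{V}_m=\mathcal{V}'_m$.
\end{prop}

\begin{proof} The class $z^m$ comes from a character of $G_{E_\infty}$. Since $\overline{\alpha}$ is the identity, $\alpha_*z^m=z^m$.

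Let $f\in\mathcal{V}_m$, and let $y\in O_m'$ be of type 2. Apply Lemma \ref{Transfer} to $\alpha^{-1}$, the point $y$, and the classes $z^m$ and $\alpha_*f$. We get an open set $\Omega\subset\abs{Y_n}$ on which $z^m$ is trivial, and on which $f$ is trivial if and only if $\alpha_*f$ splits at $y$. By Lemma \ref{Triviality}(1), $f$ is trivial on $\Omega$. So $\alpha_*f$ splits at every such $y$, and Lemma \ref{Polynomial} gives $\alpha_*f\in\mathcal{V}'_m$. The reverse inclusion follows by symmetry.
\end{proof}

\subsection{The field $C$}

By Prop. \ref{VmPreserved} with $m=1$, there is an additive bijection $\sigma\from\OO_C\to\OO_{C'}$ such that
\[ \alpha_*(cz)=\sigma(c)z. \]

\begin{prop} \label{Multiplicative} For $\lambda\in\OO_C$, the ratio $\sigma(\lambda c)/\sigma(c)$ is independent of the choice of $c\in\OO_C\backslash\set{0}$.
\end{prop}

\begin{proof} Let $m=2$ if $p$ is odd, and $m=3$ if $p=2$. By Prop. \ref{VmPreserved} we can write
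\[ \alpha_*(dz^m)=\tau(d)z^m+\nu(d)z,\qquad d\in\OO_C, \]
where $\tau(d),\nu(d)\in\OO_{C'}$, and $\tau(d)\neq 0$ for $d\neq 0$. Put $\kappa(d)=\tau(\lambda d)/\tau(d)$. We will show that
\begin{equation} \label{Limit}
\lim_{d\to 0}\kappa(d)=\frac{\sigma(\lambda c)}{\sigma(c)}
\end{equation}
for every $c\neq 0$. This suffices, since the left side does not involve $c$. The idea is that $f$ and $\lambda f$ have the same critical point, and that Lemma \ref{Transfer} carries this coincidence over to $C'$.

Fix $c\in\OO_C$, possibly zero, and fix $e\in\OO_C$ with $0<\epsilon=\abs{\sigma(e)}<1$. Choose $\rho\in\abs{C^\times}$ with $\rho>1/\abs{e}$. For $d\neq 0$, let $f=dz^m+cz$, and let $b$ be the zero of $f'$. Then
\[ f(b+w)-f(b)=\begin{cases} dw^2, & p\text{ odd},\\ (cd)^{1/2}w^2+dw^3, & p=2. \end{cases} \]
So for all sufficiently small $d$, both $f$ and $\lambda f$ split at $\eta(b,\rho)$, whereas $ez$ does not.

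By Lemma \ref{Transfer}, for large $n$ there is an open subset of $\abs{Y_n'}$ on which $\alpha_*f$ and $\alpha_*(\lambda f)$ are trivial and $\sigma(e)z$ is not. By Lemma \ref{Triviality}(2), there is a point $\eta(b',\rho')$ above this open set at which $\sigma(e)z$ does not split. This means that $\rho'\geq 1/\epsilon$. The classes
\[ \alpha_*f=\tau(d)z^m+(\nu(d)+\sigma(c))z \]
and $\alpha_*(\lambda f)$ both split at this point. We claim that
\begin{equation} \label{Critical}
\abs{m\tau(d)b'^{\,m-1}+\nu(d)+\sigma(c)}\leq\epsilon^{3/4}.
\end{equation}
For $p$ odd this is immediate from \eqref{Criterion}. For $p=2$, write $\tau=\tau(d)$. Then \eqref{Criterion} gives
\[ \abs{\tau}<\epsilon^3,\qquad \abs{\tau b'^{\,2}+(\tau b')^{1/2}+\nu(d)+\sigma(c)}<\epsilon. \]
If we had $\abs{\tau b'^{\,2}}>1$, the first two terms of this sum would have equal absolute values. This would force $\abs{\tau b'^{\,2}}=\abs{\tau}^{1/3}<1$, a contradiction. So $\abs{\tau b'^{\,2}}\leq 1$, and hence $\abs{\tau b'}^{1/2}\leq\abs{\tau}^{1/4}<\epsilon^{3/4}$. This proves the claim.

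Inequality \eqref{Critical} also holds with $(\lambda c,\lambda d)$ in place of $(c,d)$, and with the same $b'$. Eliminating $b'$, we find that for all sufficiently small $d\neq 0$,
\[ \abs{\sigma(\lambda c)+\nu(\lambda d)-\kappa(d)\big(\sigma(c)+\nu(d)\big)}\leq\max(1,\abs{\kappa(d)})\,\epsilon^{3/4}. \]
Comparing this with the case $c=0$ gives
\[ \abs{\sigma(\lambda c)-\kappa(d)\sigma(c)}\leq\max(1,\abs{\kappa(d)})\,\epsilon^{3/4}. \]
Now let $c\neq 0$. As $\sigma$ is surjective, $\epsilon$ may be taken arbitrarily small. Once $\epsilon^{3/4}<\abs{\sigma(c)}$, the last inequality forces $\abs{\kappa(d)}\leq\max(1,\abs{\sigma(\lambda c)/\sigma(c)})$. Letting $\epsilon\to 0$ gives \eqref{Limit}.
\end{proof}

\begin{proof}[Proof of Thm. \ref{MainTheorem}] Part (1) was proved above. By Prop. \ref{Multiplicative}, the map $\lambda\mapsto\sigma(\lambda)/\sigma(1)$ is an injective ring homomorphism $\OO_C\to C'$. Its image is $\sigma(1)^{-1}\OO_{C'}$, which is a ring only if $\sigma(1)$ is a unit. Thus $\OO_C\isom\OO_{C'}$. An isomorphism of valuation rings extends to a topological isomorphism of their fraction fields, and this proves (2).

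Conversely, suppose we are given isomorphisms of topological fields $E\isom E'$ and $C\isom C'$. After composing the second with a power of Frobenius, we may assume that they are compatible with the embeddings of $\FF_q$. They then induce an isomorphism $X\isom X'$, and hence an isomorphism $\Pi_{E,C}\isom\Pi_{E',C'}$.
\end{proof}

\end{document}
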